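\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\hyp}{\mathbb{H}^3}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pf}{\noindent{\bf Proof:} }
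\newcommand{\epf}{\hfill$\square$\vskip .25cm}

\begin{document}
\title{Generalized Calabi-Yau six-manifolds\\ without the $dd^J$-lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The local moduli space of an arbitrary compact generalized Calabi-Yau six-manifold, together with its period map, is described by one holomorphic function of finitely many variables. When the relevant cohomology is two-dimensional, the moduli space is the product of a line and a critical locus. We prove conversely that every singularity of the critical locus of a polynomial with algebraic coefficients occurs, as the Kuranishi space of a complex threefold with trivial canonical bundle and the rational cohomology of $S^3\times S^3$.
\end{abstract}

\section{Introduction}

We describe in this paper the deformations of a compact generalized Calabi-Yau six-manifold on which no cohomological condition is imposed. Such a structure is a closed complex pure spinor $\varphi$ with $\langle\varphi,\bar\varphi\rangle\ne0$. Hitchin \cite{H} showed that if it satisfies the $dd^J$-lemma, then the class of $\mathrm{Re}\,\varphi$ identifies the local moduli space with an open set in the even or odd real cohomology. Goto \cite{Go} proved unobstructedness and a local Torelli theorem in every dimension, each under an injectivity condition which the $dd^J$-lemma implies (see also \cite{Li}). Some condition is needed for these conclusions, since the quotients of $SL(2,\C)$ studied by Ghys \cite{Gh} and the nilmanifolds studied by Rollenske \cite{Ro} can have singular Kuranishi spaces. We have two aims: to find the statement which is true without any condition, and to show that it cannot be made more restrictive.

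The first is Theorem \ref{potential}. Let $b$ be the dimension of the even or odd cohomology, which is a symplectic vector space. The periods of infinitesimal deformations always form a Lagrangian subspace $L$, and the infinitesimal deformations with zero period form a finite-dimensional space $K$. We construct a holomorphic function $W(l,k)$ near the origin of $L\oplus K$ such that the Kuranishi space and its period map are
$$\frac{\partial W}{\partial k}=0,\qquad (l,k)\mapsto[\varphi]+l+\frac{\partial W}{\partial l}.$$
Thus every component has dimension at least $b/2$ and isotropic periods. Hitchin's theorem is the case where $K=0$ and $L\cap\bar L=0$. The structure may be twisted by any closed three-form. The function $W$ is a convergent form of the tree-level potential of Kodaira-Spencer theory \cite{BCOV,BK,Pe}, and the idea of using it comes from there. The variables $k$, which are absent under the $\partial\bar\partial$-lemma, carry all the obstructions.

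When $b=2$, the smallest possible value, this makes the Kuranishi space the product of a line and the critical locus of a function. Our second result, Theorem \ref{realize}, is a converse. For \emph{every} polynomial $f$ over $\Q$ and every complex critical point $p$, there is a compact complex threefold with trivial canonical bundle and $b=2$ whose Kuranishi space is exactly the germ $(\Crit f,p)$, nilpotents included. Its generalized Calabi-Yau deformations add just the line. In particular there are threefolds with trivial canonical bundle which are rigid but not infinitesimally rigid, a phenomenon first found for other manifolds by Bauer and Pignatelli \cite{BP}.

The converse is in the spirit of Vakil's ``Murphy's law'' \cite{V}, and its closest predecessor is the theorem of Kapovich and Millson \cite{KM}. They realize every singularity over $\Q$, up to a smooth factor, in the character scheme of a closed three-manifold, with no requirement of orientability. We need oriented manifolds and no smooth factor, and our method is different. We obtain the fundamental class of a three-manifold from $f$ by algebraic $K$-theory, and remove unwanted deformations by surgery. A branched covering argument then allows us to apply Ghys's construction of complex threefolds.

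\section{The deformation complex}

\subsection{The decomposition of forms}

Let $M$ be a compact connected oriented six-manifold with a closed real three-form $H$, which may be zero. Throughout Sections 2 and 3, $d$ stands for the twisted differential $d+H\wedge$. We write $\langle\ ,\ \rangle$ for the pairing of spinors, with values in six-forms, and put
$$\omega(\alpha,\beta)=\int_M\langle\alpha,\beta\rangle.$$
This is skew on forms of a given parity, and $\omega(d\alpha,\beta)=\pm\omega(\alpha,d\beta)$. Fix a generalized Calabi-Yau structure $\varphi$ and let $\bH$ be the complex $d$-cohomology of the same parity as $\varphi$. By Poincar\'e duality $\omega$ is a symplectic form on $\bH$. We set $b=\dim\bH$.

If $\psi$ is a pure spinor with $\langle\psi,\bar\psi\rangle\neq0$ and annihilator $E_\psi$, the complex forms decompose into the bundles $U^j_\psi=\Lambda^j\bar E_\psi\cdot\psi$, $0\le j\le6$. We write $U^j=U^j_\varphi$ and use these facts from \cite{Gu}:
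\begin{itemize}
\item $U^j$ is dual to $U^{6-j}$ under the pairing and orthogonal to the other summands;
\item $d$ maps sections of $U^j$ to sections of $U^{j-1}\oplus U^{j+1}$;
\item whether or not $\psi$ is closed, $d\psi$ is a section of $U^1_\psi\oplus U^3_\psi$.
\end{itemize}
The forms with the parity of $\varphi$ are the sum of the two Lagrangian subbundles
$$P=U^0\oplus U^2,\qquad Q=U^4\oplus U^6.$$
The pure spinors form a Lagrangian cone with tangent space $P$ at $\varphi$. Near $\varphi$ they are therefore
$$\psi=\varphi+x+\nu(x),\qquad x\in P,$$
where $\nu:P\to Q$ is fibrewise holomorphic, vanishes to second order, and is a gradient. So on small sections of $P$ there is a holomorphic function $F$, vanishing to third order, with
\begin{equation}\label{grad}
DF_x(u)=\omega(u,\nu(x)).
\end{equation}

The deformation complex (compare \cite{Go}) begins
$$\Gamma(U^0)\xrightarrow{d_0}\Gamma(U^1)\xrightarrow{d_1}\Gamma(P)\xrightarrow{d_2}\Gamma(U^1\oplus U^3),$$
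each arrow being a restriction of $d$. It is elliptic at the two middle terms. Indeed a real covector $\xi\ne0$ has a non-zero component in $\bar E_\varphi$, whose Koszul complex is exact. If $\xi\wedge\alpha=0$, we can thus cancel the top component of $\alpha$ by subtracting some $\xi\wedge\beta$, and repeat.

Choose a Hermitian metric for which the $U^j$ are orthogonal and $|\varphi|=1$, and take $\pm i\langle\varphi,\bar\varphi\rangle$ as volume form. The $L^2$ product is $(\alpha,\beta)=\omega(\alpha,\star\beta)$ for an antilinear isomorphism $\star:U^j\to U^{6-j}$, and $\star\varphi=\pm i\bar\varphi$. Let $\cP,\cQ$ be the sections of $P,Q$ in a Sobolev space $L^2_s$ with $s$ large, and $\cZ$ the closed forms in $\cP\oplus\cQ$. Hodge theory gives
$$\cP\cap\cZ=D\oplus\cT,\qquad D=\mathrm{im}\,d_1,\qquad\cT=\ker d_2\cap\ker d_1^*,$$
where $\cT$ is finite-dimensional. We let $K$ be the kernel and $L$ the image of $\cT\to\bH$, and identify $L$ with the orthogonal complement of $K$ in $\cT$. The exact forms in $\cP$ are then $D\oplus K$.

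\subsection{The slice}

\begin{definition}
The \emph{Kuranishi space} $\cM$ of $\varphi$ is the germ at $x=0$ of the analytic subspace of $\cP$ defined by
$$d_1^*x=0,\qquad d(\varphi+x+\nu(x))=0.$$
Its \emph{period map} takes $x$ to the class in $\bH$ of $\psi=\varphi+x+\nu(x)$.
\end{definition}
These equations are overdetermined elliptic for small $x$, so their solutions are smooth generalized Calabi-Yau structures. The following standard argument shows that none are missed.

\begin{prp}
Every generalized Calabi-Yau structure $C^\infty$-close to $\varphi$ is equivalent to a point of $\cM$ by a symmetry close to the identity. For $H=0$ this symmetry is a diffeomorphism followed by an exact B-field.
\end{prp}
\pf For a small real section $v=X+\xi$ of $T\oplus T^*$, let $f_t=\exp(tX)$ be defined by a Riemannian exponential map, with velocity field $X_t$. Let $B_v$ be the ordinary exterior derivative of $\xi$ plus $\int_0^1f_t^*\iota(X_t)H\,dt$, and put $g_v\psi=e^{B_v}f_1^*\psi$. Then $g_v$ commutes with $d$ and preserves purity, and the derivative of $g_v\varphi$ at $v=0$ is $d(v\cdot\varphi)$. The map $v\mapsto v\cdot\varphi$ identifies $T\oplus T^*$ with $U^1$. Consider the equation
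$$d_1^*(g_v\psi-\varphi)_P+d_0d_0^*(v\cdot\varphi)=0.$$
Its linearization in $v$ at $(0,\varphi)$ is the Laplacian on $U^1$, and its left side is orthogonal to the kernel of this Laplacian. The implicit function theorem, with the smooth form $\psi$ as parameter, gives a small solution $v$, which is smooth by elliptic regularity. The two terms are orthogonal, so the first vanishes. \epf

\subsection{A Lagrangian subspace}

Let $\cQ_0\subset\cQ$ be the annihilator of $D\oplus K$ under $\omega$, so that
\begin{equation}\label{splitQ}
\cQ=\cQ_0\oplus\star K\oplus\star D.
\end{equation}

\begin{lem}\label{prop}
The subspace $L\subset\bH$ is Lagrangian. If $L'$ is a Lagrangian complement, there is a bounded linear map $h:\cQ\to\cP$ such that
\begin{itemize}
\item $h$ vanishes on $\star K\oplus\star D$, and its image is $L^2$-orthogonal to $D\oplus K$;
\item for $y\in\cQ_0$ the form $y+hy$ is closed, with class in $L'$;
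\item $\omega(hy,y')=\omega(hy',y)$ for all $y,y'\in\cQ$.
\end{itemize}
\end{lem}
\pf Suppose first that $y=\star u\in\cQ$ annihilates $\cP\cap\cZ$. Then $u=d_2^*w$ for some $w\in L^2_{s+1}$ depending boundedly on $u$. For all $x\in\cP$ we have
$$\omega(x,y)=(dx,w)=\pm\omega(x,d\star w).$$
Thus $y$ is the $Q$-component of the exact form $\pm d\star w$.

The subspace $L$ is isotropic because $P$ is. If a closed form $z$ annihilates $L$, then what we have just shown applies to $z_Q$, so $z$ is cohomologous to a form in $\cP$. Hence $L$ is Lagrangian.

Now let $y\in\cQ_0$. The functional $\omega(\,\cdot\,,y)$ on $\cP\cap\cZ$ descends to $L$, so it equals $\omega(\,\cdot\,,z)$ for a unique $z$ in a fixed space of smooth representatives of $L'$. The first paragraph applied to $y-z_Q$ gives $x\in\cP$ such that $y+x$ is closed with class $[z]\in L'$. Since $L\cap L'=0$, this property determines $x$ modulo $D\oplus K$. We let $hy$ be the solution orthogonal to $D\oplus K$, and extend by zero using (\ref{splitQ}).

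For $y,y'\in\cQ_0$, the isotropy of $L'$ gives
$$0=\omega(y+hy,y'+hy')=\omega(hy,y')-\omega(hy',y).$$
If $y$ or $y'$ lies in $\star K\oplus\star D$, both sides of the required identity vanish. \epf

\section{The moduli space}

\subsection{The potential}

We identify $L'$ with $L^*$ by $\lambda\mapsto\omega(\,\cdot\,,\lambda)$.

\begin{thm}\label{potential}
Let $(M,\varphi)$ be any compact generalized Calabi-Yau six-manifold, possibly twisted. There is a germ of holomorphic function $W(l,k)$ on $L\oplus K$, vanishing to third order at the origin, and an isomorphism of analytic germs
$$\cM\cong\{(l,k):\partial W/\partial k=0\}$$
under which the period map is $[\varphi]+l+\partial W/\partial l$.
\end{thm}
\pf For small $t=(l,k)\in\cT$ the equation
$$x=t+h\nu(x)$$
has a unique small solution $x(t)\in\cP$, holomorphic in $t$, and $d_1^*x(t)=0$. Writing $\nu=\nu(x(t))$, we define
$$W(t)=F(x(t))-\tfrac12\,\omega(h\nu,\nu).$$
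By (\ref{grad}) and the symmetry of $h$, its derivative in the direction $\tau\in\cT$ is
\begin{equation}\label{dW}
DW_t(\tau)=\omega(\dot x,\nu)-\omega(h\dot\nu,\nu)=\omega(\tau,\nu).
\end{equation}
Decompose $\nu=\nu_0+\nu_K+\nu_D$ according to (\ref{splitQ}). Since $K$ is orthogonal to $D$, (\ref{dW}) shows that the components of $\partial W/\partial k$ are linear coordinates of $\nu_K$.

Put $\psi=\varphi+x(t)+\nu$. The forms $\varphi$, $t$ and $\nu_0+h\nu$ are closed, so
\begin{equation}\label{dpsi}
d\psi=d\nu_K+d\nu_D.
\end{equation}
We show that $\nu_D$ is determined by $\nu_K$. Integration by parts gives, for $u\in\cP$,
$$(d\star u)_5=\pm\star d_1^*u,$$
where the subscript denotes the component in $U^5$. So $(d\nu_K)_5=0$. Using the Green's operator on $U^1$, we also get a bounded linear map $S:L^2_{s-1}(U^5)\to\star D$ with $S(dy)_5=y$ for all $y\in\star D$.

Next, $U^1_\psi\oplus U^3_\psi$ is spanned by the Clifford products of three vectors with $\psi$. It therefore depends holomorphically on $x$, and is a graph over $U^1\oplus U^3$. Since it contains $d\psi$, we have $(d\psi)_5=a(x)\,d\psi$ for a bundle map $a(x)$, holomorphic in $x$, with $a(0)=0$. Substituting in (\ref{dpsi}),
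$$\nu_D=S\,a(x)\,d(\nu_K+\nu_D).$$
The operator $S\,a(x)\,d$ has small norm on $\cQ$. Hence $\nu_D=C(t)\nu_K$ for a holomorphic family of bounded operators $C(t)$, and the equation $\nu_K=0$ implies $d\psi=0$.

Conversely, suppose that $d_1^*x=0$ and $x+\nu(x)$ is closed. Then $x+\nu(x)$ annihilates the exact forms $D\oplus K$, and so $\nu(x)\in\cQ_0$. It follows that $x-h\nu(x)$ is closed and orthogonal to $D$, so it is an element $t$ of $\cT$. Thus $x=x(t)$ and $\nu_K=0$. In both directions the new equations were obtained by applying holomorphic families of linear maps to the old ones. The two analytic spaces therefore agree, including their nilpotents.

Finally, on $\cM$ we have $[\psi]=[\varphi]+l+[\nu+h\nu]$. The last class lies in $L'$, and by (\ref{dW}) it pairs with $\tau\in L$ to give $DW_t(\tau)$. \epf

\subsection{Consequences}

\begin{cor}\label{conseq}
For every compact generalized Calabi-Yau six-manifold:

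\noindent a) each irreducible component of $\cM$ has dimension at least $b/2$, and the period map pulls $\omega$ back to zero on its smooth locus;

\noindent b) the period map is an immersion if and only if $K=0$, and then $\cM$ is smooth with Lagrangian image;

\noindent c) the $dd^J$-lemma holds if and only if $K=0$ and $L\cap\bar L=0$, and then the real part of the period map identifies $\cM$ with an open set in the real cohomology;

\noindent d) if $b=2$, then $\cM\cong(\C,0)\times(\Crit W_0,0)$, where $W_0(k)=W(0,k)$.
\end{cor}
\pf The space $\cM$ is defined by $\dim K$ equations in $b/2+\dim K$ variables. On it the one-form $(\partial W/\partial l)\,dl$ equals $dW$ and so is closed. This proves a). The Zariski tangent space is $L\oplus K$, which gives b).

Hitchin's operator $J$ has eigenbundles $P$ and $Q=\bar P$. A real form $x+\bar x$ with $x\in\cP$ is thus exact and killed by $dJ$ precisely when $x$ is closed and $\mathrm{Re}\,[x]=0$. The $dd^J$-lemma asserts that then $x\in D$. This is the injectivity of $t\mapsto\mathrm{Re}\,[t]$ on $\cT$, and c) follows.

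For d), note that $(u,\varphi)$ is a constant multiple of $\omega(u,\bar\varphi)$. So $\varphi$ is orthogonal to $D\oplus K$, and rescaling $\psi$ preserves $\cM$. If $b=2$ then $L=\C[\varphi]$, and we take $L'=\C[\bar\varphi]$. Rescaling multiplies $1+l=\omega(\psi,\bar\varphi)/\omega(\varphi,\bar\varphi)$ by the same factor. Hence $\cM$ is the product of a line and its subspace $l=0$. \epf

\noindent{\bf Remark:} Part d) is a real restriction. It says that $\cM$ has a minimal embedding in which the number of equations is less than the number of variables. For example, the product of a line with $\Spec\C[x,y]/(x,y)^2$ cannot occur when $b=2$.

\section{Three-manifolds}

We turn to the converse. Fix $f\in\Q[x_1,\dots,x_n]$, put $g_i=\partial f/\partial x_i$, and let $p\in\C^n$ be a point of the scheme $\Crit f$ defined by the $g_i$. Let $G=PGL(2,\C)$, with Lie algebra $\g$. The aim of this section is to find a representation of a three-manifold group in $G$ whose deformation space is $(\Crit f,p)$.

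\subsection{The local ring}

Let $A$ be the localization of $\Q[x]/(g_1,\dots,g_n)$ at the kernel of evaluation at $p$. We write $p:A\to\C$ for evaluation, and use it to make $\C$ an $A$-module. For an Artin local $\C$-algebra $R$, the $R$-points of $(\Crit f,p)$ are the ring homomorphisms $A\to R$ lifting $p$.

The critical value $f(p)$ is algebraic. Composing $f$ with the minimal polynomial of $f(p)$ does not change $A$, so we may assume $f(p)=0$. Since $f$ is locally constant on its critical set, it is then \emph{nilpotent} in $A$.

The map $\alpha\mapsto(\alpha(x_i))$ identifies $\Der(A,\C)$ with the kernel of the Hessian of $f$ at $p$. Let $\beta$ denote a square-zero extension of commutative $\Q$-algebras
$$0\to\C\to A_\beta\to A\to0.$$
Lifting the $x_i$ gives a homomorphism $\theta:\Q[x]\to A_\beta$ with $\theta(g_i)\in\C$. We put
$$[\alpha,\beta]=\sum_i\alpha(x_i)\,\theta(g_i).$$
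Changing the lifts changes $(\theta(g_i))$ by an arbitrary vector in the image of the Hessian. As the Hessian is symmetric, $[\alpha,\beta]$ is well defined. If it vanishes for all $\alpha$, we can arrange that every $\theta(g_i)=0$. Thus
\begin{equation}\label{nondeg}
[\alpha,\beta]=0\ \text{ for all }\alpha\quad\Longrightarrow\quad\beta\text{ splits}.
\end{equation}

\subsection{A homology class}

A derivation $\alpha$ defines a class $\alpha_r\in H^1(GL_r(A),\mathfrak{gl}_r(\C))$ by $u\mapsto\alpha(u)p(u)^{-1}$. An extension $\beta$ defines the class $\beta_r\in H^2(GL_r(A),\mathfrak{gl}_r(\C))$ of the group extension $GL_r(A_\beta)\to GL_r(A)$. In the same way we have classes $\hat\alpha,\hat\beta$ for $PGL_2(A)$ with coefficients in $\g$.

\begin{prp}\label{class}
There are $z\in H_3(PGL_2(A),\Z)$ and a constant $\kappa\neq0$ such that, for all $\alpha$ and $\beta$,
$$\langle\tr(\hat\alpha\cup\hat\beta),z\rangle=\kappa\,[\alpha,\beta].$$
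\end{prp}

The proof starts from the class of $f$ modulo the square of its Jacobian ideal, which is the datum that Joyce \cite{Jo} uses to define a d-critical locus. Hochschild and cyclic homology are taken over $\Q$, and $B$, $S$ now denote Connes' operators. We need the following results.

\vskip .2cm
\noindent (i) Let $(\cA,\delta)$ be a free graded-commutative resolution of a commutative $\Q$-algebra. The map
$$\pi(a_0\otimes\dots\otimes a_r)=a_0\,da_1\cdots da_r/r!,$$
with Koszul signs, is a quasi-isomorphism from the Hochschild mixed complex of $\cA$ to $(\Omega_\cA,\delta,d)$. The Hodge summand $HC^{(i)}$ is computed by $\Omega_\cA^{\le i}[2i]$ (\cite{BV}, \cite[\S5.4]{Lo}).

\vskip .2cm
\noindent (ii) Let $A$ be essentially of finite type over $\Q$, and write $\mathcal F_E$ for the homotopy fibre of $E\to\mathbb H_{cdh}(-,E)$. The Chern character and $B$ give equivalences $\mathcal F_K\simeq\mathcal F_{HN}\simeq\Omega^{-1}\mathcal F_{HC}$, and
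$$\pi_2\mathbb H_{cdh}(A,HC^{(1)})=\mathbb H^0_{cdh}(A,\cO\to\Omega^1)$$
(\cite[Theorem 1.6 and \S2]{CHW}, which rests on \cite{CHSW}). In particular, if $c\in HC^{(1)}_2(A)$ vanishes in this last group, then $Bc\in HN_3(A)$ is the Chern character of an element of $K_3(A)$.

\vskip .2cm
\noindent (iii) The Chern character followed by $HN_3\to HH_3$ is the Dennis trace. This is the Hurewicz map to $H_3(GL(A),\Z)$ followed by
$$[u_1|u_2|u_3]\mapsto\mathrm{Tr}\big((u_1u_2u_3)^{-1}\otimes u_1\otimes u_2\otimes u_3\big)$$
(\cite[\S8.4 and \S11.4]{Lo}).

\vskip .2cm
\noindent (iv) For a local ring $A$ with infinite residue field, $H_3(GL(A),\Z)$ is generated by the images of $H_3(GL_2(A),\Z)$ and of the third homology of the diagonal subgroup of $GL_3(A)$. This is the stability theorem of Nesterenko and Suslin \cite{NS}, by which $H_3(GL)/H_3(GL_2)=K_3^M$.

\vskip .25cm
\noindent{\bf Proof of Proposition \ref{class}:} Resolve $\Q[x]/(g_1,\dots,g_n)$ by $\cA$, with $\cA_0=\Q[x]$ and generators $e_i$ of degree one satisfying $\delta e_i=g_i$. Let $q:\cA\to A$ be the natural map. Since
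$$\delta\Big(\sum e_i\,dx_i\Big)=df,$$
the pair $(\sum e_i\,dx_i,-f)$ is a cyclic cycle. By (i) it defines $c\in HC_2^{(1)}(A)$ with $Sc=-f$, and $Bc\in HH_3(A)$ is the image of $\sum de_i\,dx_i$.

The group $\mathbb H^0_{cdh}(A,\cO\to\Omega^1)$ injects into $H^0_{cdh}(A,\cO)$, and there $c$ becomes $Sc=-f$. This is zero, because $f$ is nilpotent and the reduced subscheme is a $cdh$ cover. By (ii) and (iii), $Bc$ is the Dennis trace of some $\tilde z\in H_3(GL_r(A),\Z)$.

Choose a linear section $\sigma$ of $A_\beta\to A$, and regard $\beta$ as the Hochschild cocycle $\beta(a,a')=\sigma(a)\sigma(a')-\sigma(aa')$. The formula in (iii) pulls the Hochschild cocycles $\alpha\cup\beta$ and $\beta\cup\alpha$ back to $\tr(\alpha_r\cup\beta_r)$ and $\tr(\beta_r\cup\alpha_r)$. These two classes are equal, so
\begin{equation}\label{dennis}
\langle\tr(\alpha_r\cup\beta_r),\tilde z\rangle=\tfrac12\langle\alpha\cup\beta+\beta\cup\alpha,Bc\rangle.
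\end{equation}

We evaluate the right side on $\cA$. Consider the one-cochain $\eta=\theta-\sigma q:\cA_0\to\C$. Its Hochschild coboundary is $-q^*\beta$. Also $\eta\delta$ is the derivation $\beta':\cA\to\C$, supported in degree one, with $\beta'(e_i)=\theta(g_i)$. So $q^*\beta$ is cohomologous to $\pm\beta'$. The derivations $\alpha$ and $\beta'$ are linear functionals on $\Omega^1_\cA$, of total degrees $1$ and $2$. Their product is a functional on $\Omega^2_\cA$ whose pull-back by $\pi$ is the symmetrization $\frac12(\alpha\cup\beta'+\beta'\cup\alpha)$, and whose value on $\sum de_i\,dx_i$ is $\pm\sum\alpha(x_i)\theta(g_i)$. Thus (\ref{dennis}) is $\pm[\alpha,\beta]$, with a sign independent of $\alpha$ and $\beta$.

It remains to reduce the rank. The extension of abelian groups $\C\to A_\beta^*\to A^*$ splits, because $\C$ is divisible, so $\beta_1=0$. Hence $\beta_3$ vanishes on the diagonal subgroup, and by (iv) we may replace $\tilde z$ by a class in $H_3(GL_2(A),\Z)$. Moreover $\tr\beta_2=\det^*\beta_1=0$, so the scalar summand of $\mathfrak{gl}_2=\g\oplus\C$ contributes nothing. We take for $z$ the image of this class in $H_3(PGL_2(A),\Z)$. \epf

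\subsection{The group}

Write $x(a)$ and $y(a)$ for the upper and lower elementary matrices. Given finitely many units $u_i\in A$, let $\Pi\subset PGL_2(A)$ be generated by $x(1)$, $y(1)$ and the $\diag(u_i,1)$. It contains $x(a)$ and $y(a)$ for every $a$ in the ring $A'=\Z[u_i^{\pm1}]$.

As $A$ is local, $GL_2(A)$ is generated by elementary matrices and the $\diag(u,1)$, and each element of $A$ is a unit or one plus a unit. So we can choose the $u_i$ such that $z$ comes from a class in $H_3(\Pi,\Z)$, which we also call $z$. We may further assume that $2$ is one of the $u_i$ and that $A$ is a localization of $A'$. The next lemma is an infinitesimal statement of Borel-Tits type \cite{BT}.

\begin{lem}\label{group}
We have $H^0(\Pi,\g)=0$ and $H^1(\Pi,\C)=0$, and $\alpha\mapsto\hat\alpha$ is an isomorphism $\Der(A,\C)\to H^1(\Pi,\g)$.
\end{lem}
\pf No non-zero vector of $\g$ is fixed by both $x(1)$ and $y(1)$. This gives the first assertion. It also gives injectivity, since the cocycle $\hat\alpha$ vanishes on these two elements and determines $\alpha$ on $A'$.

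Let $t=\diag(2,1)$. Then $x(1)$ and $y(1)$ are conjugate to their squares by $t^{\pm1}$. The element $w=x(1)y(-1)x(1)$ conjugates each $\diag(u_i,1)$ to its inverse. So $H^1(\Pi,\C)=0$.

A class in $H^1(\Pi,\g)$ is a lift of $p:\Pi\to G$ to $PGL_2(\C[\epsilon])$, with $\epsilon^2=0$, up to conjugation. We can assume that the lift $\tilde t$ of $t$ is diagonal. The lifts of the $\diag(u_i,1)$ commute with it, and so are diagonal too.

The exponential map is a local isomorphism at nilpotent elements. So for $a\in A'$ the lift of $x(a)$ is $\exp Y$ for a unique $Y$ reducing to the nilpotent logarithm. The relation $t\,x(a)\,t^{-1}=x(a)^2$ gives $\Ad(\tilde t)Y=2Y$, which forces $Y$ to be strictly upper triangular. Thus $x(a)$ lifts to $x(s(a))$ for an additive map $s:A'\to\C[\epsilon]$. Similarly $y(1)$ lifts to some $y(s')$.

After a diagonal conjugation we have $s(1)=1$. Since $w^2=1$, the matrix $x(1)y(-s')x(1)$ has trace zero, so $s'=1$. If $\diag(u_i,1)$ lifts to $\diag(\tilde u_i,1)$, then $s(u_ia)=\tilde u_is(a)$. Hence $\tilde u_i=s(u_i)$ and $s$ is a ring homomorphism. It extends to $A$, and it induces the given lift on the generators of $\Pi$. \epf

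\subsection{Surgery}

\begin{thm}\label{three}
There are an oriented rational homology three-sphere $N$ and a representation $\rho:\pi_1N\to G$, with $H^0(\pi_1N,\g)=0$, whose formal deformation space is the completion of $(\Crit f,p)$.
\end{thm}
\pf Every three-dimensional integral homology class is represented by a closed connected oriented three-manifold. Represent $z$ by $\rho_A:\pi_1N\to\Pi$. After taking connected sums with copies of $S^1\times S^2$, we can assume $\rho_A$ is surjective. Among all such choices take one which minimizes $\dim H^1(N,\g)+\dim H^1(N,\C)$. We claim that the injection
\begin{equation}\label{inflate}
H^1(\Pi,V)\to H^1(N,V)
\end{equation}
is an isomorphism for both $V=\g$ and $V=\C$.

If not, some class $u$ restricts to a non-zero equivariant homomorphism $\ker\rho_A\to V$. Its image spans $V$, which is irreducible and has an invariant non-degenerate quadratic form. By polarization there is $\gamma\in\ker\rho_A$ with $(u(\gamma),u(\gamma))\ne0$.

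Represent $\gamma$ by a knot with exterior $Y$, meridian $\mu$ and a longitude $\lambda$. Let $N_j$ be the filling of $Y$ along $\mu+j\lambda$, so that $N_0=N$. The classifying map $N\to B\Pi$ can be made constant near the knot. Each $N_j$ therefore represents $z$, again by a surjective homomorphism, and
$$H^1(N_j,V)=\{v\in H^1(Y,V):v(\mu)+j\,v(\lambda)=0\}.$$
For all but finitely many $j$, neither of our two dimensions exceeds its value at $j=0$.

Suppose that for our $V$ the generic dimension equals that at $j=0$. Then these kernels form a vector bundle for complex $j$ near $0$. So $u$ extends to a section $u+ju'+\cdots$, and we have
$$u(\mu)=0,\qquad u'(\mu)=-u(\lambda).$$
The cup product of two classes on $Y$ evaluates to zero on $\partial Y$, so
$$0=(u(\mu),u'(\lambda))-(u(\lambda),u'(\mu))=(u(\lambda),u(\lambda)).$$
This contradicts the choice of $\gamma$. Hence the dimension drops for generic $j$, contrary to minimality, and the claim is proved.

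Put $\rho=p\circ\rho_A$. By Lemma \ref{group} and (\ref{inflate}), $N$ is a rational homology sphere and $H^0(\pi_1N,\g)=0$. Moreover, the map $s\mapsto s\circ\rho_A$, from $R$-points of $(\Crit f,p)$ to deformations of $\rho$ over $R$, is bijective on tangent spaces. It is enough to show that it is formally smooth.

Let $R'\to R$ be a small extension with kernel $\C$, and suppose that $s\circ\rho_A$ lifts to $R'$. The pull-back of $R'$ by $s:A\to R$ is an extension $\beta$ of $A$. The obstruction to lifting the representation is $\rho_A^*\hat\beta$, which is therefore zero. By Proposition \ref{class}, for every $\alpha$,
$$\kappa[\alpha,\beta]=\langle\tr(\rho_A^*\hat\alpha\cup\rho_A^*\hat\beta),[N]\rangle=0.$$
By (\ref{nondeg}) the extension splits, so $s$ lifts to $R'$. Since (\ref{inflate}) is surjective, we can modify the lift by a derivation to obtain any given lift of the representation, up to conjugation. \epf

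\section{Complex threefolds}

\subsection{Contracting maps}

Ghys \cite{Gh} deformed the quotient of $SL(2,\C)$ by a lattice by letting the lattice act also on the other side, through a representation close to the trivial one. Such an action is proper whenever there is an equivariant contraction of hyperbolic space $\hyp$ (see Gu\'eritaud and Kassel \cite{GK}). Our $N$ need not be hyperbolic and $\rho$ is not small, but both difficulties disappear if we allow orbifolds. Contractions of degree one between particular orbifolds were constructed by Lakeland and Leininger \cite{LL}; we need them for an arbitrary underlying manifold.

\begin{lem}\label{contract}
Let $N$ be a closed connected oriented three-manifold, $\rho:\pi_1N\to G$ a representation, and $\varepsilon>0$. There are a cocompact lattice $\Gamma\subset G$ with $\Gamma\backslash\hyp\cong N$ and a smooth $\varepsilon$-Lipschitz map $\Phi:\hyp\to\hyp$ such that $\Phi(\gamma x)=\rho(\gamma)\Phi(x)$ for $\gamma\in\Gamma$.
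\end{lem}
Here $\rho$ is pulled back by the surjection $\Gamma\to\pi_1N$, whose kernel is generated by the torsion elements \cite{Arm}.
\vskip .25cm
\pf By Hilden, Lozano and Montesinos \cite{HLM}, there is a covering $\pi:N\to S^3$ branched over the Borromean rings. Let $e$ be a common multiple of its local degrees.

The Borromean rings with cone angle $\pi$ form a Euclidean orbifold, and with cone angle $2\pi/r$, $r\ge3$, a hyperbolic orbifold \cite[Chapter 13]{Th}. Each is glued from eight combinatorial cubes in the same pattern. We fix $r=4e$, and identify the two by a homeomorphism of pairs which is $C$-Lipschitz from the hyperbolic to the Euclidean metric.

The Euclidean orbifold is the quotient of $\R^3$ by the group generated by half-turns about the $\Z^3$-translates of the lines
$$(t,0,\tfrac12),\qquad(\tfrac12,t,0),\qquad(0,\tfrac12,t).$$
Multiplication by an odd integer $j$ takes each of these axes to another. It therefore induces a map $m_j:S^3\to S^3$ which is branched over the rings, sends them into themselves, has local degrees $1$ or $2$, and multiplies Euclidean lengths by $j$.

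The composite $m_j\pi$ is again branched over the rings, with local degrees dividing $2e$. So the hyperbolic metric pulls back by $m_j\pi$ to a hyperbolic orbifold structure $\Gamma_j\backslash\hyp$ on $N$. Let $N_E$ denote $N$ with the Euclidean cone metric pulled back by $\pi$, which is independent of $j$. Then the identity map $\Gamma_j\backslash\hyp\to N_E$ is $C/j$-Lipschitz.

A piecewise smooth section of the flat $\hyp$-bundle over $N$ defined by $\rho$ is a Lipschitz equivariant map from the universal cover of $N_E$ to $\hyp$. Composing, we obtain equivariant maps $\hyp\to\hyp$ with Lipschitz constant $O(1/j)$. To smooth them, convolve with a fixed radial bump function in the hyperboloid model of the target and normalize. This preserves equivariance, and multiplies a small Lipschitz constant by a bounded factor. \epf

Take $\varepsilon<1$ and let $\Gamma$ act on $G$ by
$$\gamma\cdot g=\gamma\,g\,\rho(\gamma)^{-1}.$$
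The contraction $g\circ\Phi$ has a unique fixed point, and assigning it to $g$ defines a continuous equivariant map $G\to\hyp$. This map is proper: if the fixed point lies in a compact set $C$, then $g\Phi(C)$ meets $C$. So the action on $G$ is properly discontinuous and cocompact. It is free, because an element of a stabilizer has finite order, hence lies in $\ker\rho$, and so acts by left translation. Thus
$$X=\Gamma\backslash G$$
is a compact complex threefold. The bi-invariant holomorphic volume form of $G$ descends to a form $\Omega$ on $X$, and the Killing form identifies the holomorphic tangent bundle $\Theta_X$ with its dual.

\subsection{A vanishing theorem}

Because $G$ is Stein, and $\Gamma$ acts on left-invariant vector fields by $\Ad\rho$, we have
\begin{equation}\label{stein}
H^i(X,\cO)=H^i(\Gamma,\cO(G)),\qquad H^i(X,\Theta_X)=H^i(\Gamma,\cO(G)\otimes\g).
\end{equation}
We shall compare these with the contribution of the constant functions. Such a comparison is due to Ghys \cite{Gh} for trivial $\rho$, and Jamin \cite{Ja} considers general proper actions of torsion-free lattices. We need to allow torsion, and give an independent proof by perturbing the Bochner formula of Matsushima-Murakami and Raghunathan \cite{MM,Ra}.

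\begin{prp}\label{vanish}
Suppose $\varepsilon$ is less than a certain universal constant. For $V=\C$ and for $V=\g$ (with the action $\Ad\rho$), the map $H^i(\Gamma,V)\to H^i(\Gamma,\cO(G)\otimes V)$ is injective for all $i$ and bijective for $i=0,1$.
\end{prp}
\pf Let $V_m$ be the irreducible representation of $G$ of dimension $2m+1$. By the Peter-Weyl theorem, $\cO(G)$ consists of the series $\sum_{m\ge0}a_m$, with $a_m\in V_m\otimes V_m^*$, whose norms decay faster than any exponential in $m$. The group $\Gamma$ acts on $V_m$ through its inclusion in $G$ and on $V_m^*$ through $\rho$. The term $m=0$ is a direct summand, which gives injectivity.

Now let $m\ge1$ and $E_m=V_m\otimes V_m^*\otimes V$. A point of $\hyp$ is a maximal compact subgroup of $G$, and so determines a metric on each of these representations. Over $x\in\hyp$ we use the metric of $x$ on $V_m$ and the metric of $\Phi(x)$ on $V_m^*\otimes V$. This is a $\Gamma$-invariant metric, and the flat connection decomposes as
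$$\nabla+\vartheta+\vartheta'.$$
Here $\nabla$ is unitary. The form $\vartheta'$ is pulled back by $\Phi$, so that $|\vartheta'|\le C\varepsilon m$ for a universal $C$. The form $\vartheta=\sum e^iJ_i$, written in an orthonormal coframe, acts on $V_m$ and is parallel, and the $J_i$ are the Hermitian angular momentum matrices of spin $m$.

Consider equivariant forms, with $L^2$ norms taken over a fundamental domain. Since $\vartheta$ is parallel and Hermitian, the anticommutators $\{d_\nabla,\vartheta^*\}=\sum J_i\nabla_i$ and $\{d_\nabla^*,\vartheta\}=-\sum J_i\nabla_i$ cancel. Therefore
$$\|(d_\nabla+\vartheta)\alpha\|^2+\|(d_\nabla+\vartheta)^*\alpha\|^2\ \ge\ (\{\vartheta,\vartheta^*\}\alpha,\alpha).$$
On $0$-forms, $\{\vartheta,\vartheta^*\}=\sum J_i^2=m(m+1)$. On $1$-forms it is the matrix $m(m+1)\delta_{ij}+[J_i,J_j]$. Its eigenvalues on the summands of $V_1\otimes V_m$ of spin $m+1$, $m$, $m-1$ are $m^2$, $m^2+m+1$, $(m+1)^2$. For small $\varepsilon$, independent of $m$, we can thus absorb $\vartheta'$. The differential of the flat connection then satisfies
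\begin{equation}\label{gap}
\|d\alpha\|^2+\|d^*\alpha\|^2\ge\tfrac14m^2\|\alpha\|^2
\end{equation}
in degrees $0$ and $1$. By Hodge theory on the orbifold, $H^0(\Gamma,E_m)=H^1(\Gamma,E_m)=0$.

A cocycle with values in $\cO(G)\otimes V$ thus has components $c_m(\gamma)=\gamma b_m-b_m$ for $m\geq1$, and we must show that $\sum b_m$ converges. Choose a smooth compactly supported $\chi$ on $\hyp$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$, and consider the equivariant section
$$\sigma(x)=\sum_\gamma\chi(\gamma^{-1}x)\,\gamma b_m=b_m+\sum_\gamma\chi(\gamma^{-1}x)\,c_m(\gamma).$$
Over a compact fundamental domain the sum runs over a fixed finite set $\Sigma\subset\Gamma$. There our metric agrees with the Peter-Weyl norm to within a factor $C_1^m$. Applying (\ref{gap}) to $\sigma$ gives
$$|b_m|\le C_2^m\max_{\gamma\in\Sigma}|c_m(\gamma)|,$$
with $C_2$ independent of $m$. So $|b_m|$ decays faster than any exponential. \epf

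\subsection{The Kuranishi space}

\begin{thm}\label{realize}
Let $f\in\Q[x_1,\dots,x_n]$ and let $p\in\C^n$ be a critical point of $f$. There is a compact complex threefold $X$, with a nowhere vanishing holomorphic three-form $\Omega$ and the rational cohomology of $S^3\times S^3$, such that
\begin{itemize}
\item the Kuranishi space $\Def(X)$ of complex structures is isomorphic to $(\Crit f,p)$;
\item the Kuranishi space $\cM$ of the generalized Calabi-Yau structure $\Omega$ is isomorphic to $(\C,0)\times(\Crit f,p)$.
\end{itemize}
\end{thm}
\pf Take $(N,\rho)$ from Theorem \ref{three} and form $X$, with $\varepsilon$ as in Proposition \ref{vanish}. Both $\Gamma$ and $G$ have the rational cohomology of $S^3$, and $\Gamma$ acts trivially on that of $G$. The Cartan-Leray spectral sequence gives the cohomology of $X$.

For an Artin local $\C$-algebra $R$ the kernel of $G(R)\to G$ is torsion-free. So a deformation of $\rho$ as a representation of $\Gamma$ kills the torsion elements, and is the same as a deformation on $\pi_1N$.

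Since $G$ is Stein, the deformations of $X$ over $R$ are the lifts of the $\Gamma$-action to $G\times\Spec R$, up to conjugation. Their tangent and obstruction spaces are $H^1$ and $H^2$ of $\Gamma$ with coefficients in $\cO(G)\otimes\g$. Deforming $\rho$ deforms the action, and the induced maps on these spaces are those of Proposition \ref{vanish}. They are bijective on tangent spaces and injective on obstructions, so they identify the formal deformation spaces. By Theorem \ref{three}, $\Def(X)$ and $(\Crit f,p)$ have isomorphic completed local rings, and by Artin's theorem \cite{Ar} they are isomorphic as analytic germs.

For the second statement, (\ref{stein}) and Proposition \ref{vanish} give $H^1(X,\cO)=0$ and $H^0(X,\Theta_X)=0$. By Serre duality and the Killing form,
$$H^{3,1}=H^{3,2}=H^{1,0}=0.$$
In the present case
$$P=\Lambda^{1,0}\oplus\Lambda^{3,0}\oplus\Lambda^{2,1}\oplus\Lambda^{3,2},$$
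and we choose the metric so that different types are orthogonal. The parts of $\cT$ in degrees $1$ and $5$ then vanish. The maps $\nu$ and $h$ take three-forms to three-forms, and hence so does $t\mapsto x(t)$. Thus $\cM$ consists of closed decomposable three-forms. Passing to their complex structures defines a map $\cM\to\Def(X)$.

Let $\psi$ be a point of $\cM$ over $R$, and lift it to a decomposable form $\psi'$ over a small extension $R'$. Then $d\psi'$ is a closed form of type $(3,1)+(2,2)$. Its $(2,2)$ part represents, in $H^{2,2}=H^2(X,\Theta_X)$, the obstruction to lifting the complex structure. If this vanishes, we can correct $\psi'$ by a $(2,1)$-form so that $d\psi'$ has type $(3,1)$. As $H^{3,1}=0$, a further correction by a $(3,0)$-form makes $\psi'$ closed. Subtracting an element of $D$ puts it in $\cM$.

The same argument shows that $\cT\to H^{2,1}=H^1(X,\Theta_X)$ is surjective, and its kernel is $\C\Omega$. So $\cM\to\Def(X)$ is smooth of relative dimension one, which proves the theorem. \epf

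\noindent{\bf Examples:}

\noindent 1. Take $f=x^{k+1}$ with $k\ge2$. Then $X$ is rigid, with $\Def(X)=\Spec\C[x]/(x^k)$. The real period map is a homeomorphism from $\cM$ onto an open set in $H^3(X,\R)$, although $K\ne0$. So the topological conclusion of Hitchin's theorem can hold when the $dd^J$-lemma fails.

\noindent 2. Take $f=\sum y_ir_i(x)$, where the $r_i$ are arbitrary polynomials over $\Q$. The scheme $\{r_i=0\}$ is a retract of $\Crit f$. Thus every singularity defined over $\Q$ is a retract of the Kuranishi space of one of these threefolds.

\noindent 3. Algebraic coefficients are covered too. If $a$ has minimal polynomial $m$ and $f\in\Q[s,x]$, then the critical locus of $f(a,x)$ is the part of the critical locus of $f(s,x)+t\,m(s)$ on which $s=a$.
\vskip .25cm
\noindent{\bf Remarks:}

\noindent 1. Theorem \ref{realize} is false for arbitrary complex coefficients. On a given smooth manifold the isomorphism class of a rigid complex structure is open in a separable metric space, so there are only countably many rigid compact complex manifolds. But the Jacobian algebras of $x^3+y^3+z^3+\lambda xyz$ fall into uncountably many finite-dimensional isomorphism classes \cite{MY}.

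\noindent 2. For $b=2$, then, being the product of a line and a holomorphic critical locus is necessary, and it is sufficient when the function is a polynomial with algebraic coefficients. We have not decided which of the remaining holomorphic critical loci occur, nor which dependence of $W$ on the periods $l$ is possible when $b>2$. Our examples all have infinite fundamental group, and we make no claim about which singularities arise in the simply connected case.

\begin{thebibliography}{99}
\bibitem{Arm} M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, {\it Proc. Cambridge Philos. Soc.} {\bf 64} (1968), 299--301.
\bibitem{Ar} M. Artin, On the solutions of analytic equations, {\it Invent. Math.} {\bf 5} (1968), 277--291.
\bibitem{BK} S. Barannikov and M. Kontsevich, Frobenius manifolds and formality of Lie algebras of polyvector fields, {\it Internat. Math. Res. Notices} (1998), 201--215.
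\bibitem{BP} I. Bauer and R. Pignatelli, Rigid but not infinitesimally rigid compact complex manifolds, {\it Duke Math. J.} {\bf 170} (2021).
\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes, {\it Comm. Math. Phys.} {\bf 165} (1994), 311--427.
\bibitem{BT} A. Borel and J. Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, {\it Ann. of Math.} {\bf 97} (1973), 499--571.
\bibitem{BV} D. Burghelea and M. Vigu\'e-Poirrier, Cyclic homology of commutative algebras I, in {\it Lecture Notes in Math.} {\bf 1318}, Springer (1988), 51--72.
\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting and C. Weibel, Cyclic homology, cdh-cohomology and negative $K$-theory, {\it Ann. of Math.} {\bf 167} (2008), 549--573.
\bibitem{CHW} G. Corti\~nas, C. Haesemeyer and C. Weibel, $K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst, {\it J. Amer. Math. Soc.} {\bf 21} (2008), 547--561.
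\bibitem{Gh} \'E. Ghys, D\'eformations des structures complexes sur les espaces homog\`enes de $SL(2,\C)$, {\it J. reine angew. Math.} {\bf 468} (1995), 113--138.
\bibitem{Go} R. Goto, On deformations of generalized Calabi-Yau, hyperK\"ahler, $G_2$ and $Spin(7)$ structures I, arXiv:math/0512211.
\bibitem{Gu} M. Gualtieri, Generalized complex geometry, {\it Ann. of Math.} {\bf 174} (2011), 75--123.
\bibitem{GK} F. Gu\'eritaud and F. Kassel, Maximally stretched laminations on geometrically finite hyperbolic manifolds, {\it Geom. Topol.} {\bf 21} (2017), 693--840.
\bibitem{HLM} H. M. Hilden, M. T. Lozano and J. M. Montesinos, The Whitehead link, the Borromean rings and the knot $9_{46}$ are universal, {\it Collect. Math.} {\bf 34} (1983), 19--28.
\bibitem{H} N. Hitchin, Generalized Calabi-Yau manifolds, {\it Q. J. Math.} {\bf 54} (2003), 281--308.
\bibitem{Ja} T. Jamin, On the Teichm\"uller stack of homogeneous spaces of $SL(2,\C)$, arXiv:2102.12364.
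\bibitem{Jo} D. Joyce, A classical model for derived critical loci, {\it J. Differential Geom.} {\bf 101} (2015), 289--367.
\bibitem{KM} M. Kapovich and J. Millson, On representation varieties of 3-manifold groups, {\it Geom. Topol.} {\bf 21} (2017), 1931--1968.
\bibitem{LL} G. Lakeland and C. Leininger, Strict contractions and exotic $SO_0(d,1)$ quotients, arXiv:1606.02609.
\bibitem{Li} Y. Li, On deformations of generalized complex structures: the generalized Calabi-Yau case, arXiv:hep-th/0508030.
\bibitem{Lo} J.-L. Loday, {\it Cyclic homology}, Springer (1992).
\bibitem{MY} J. Mather and S. S.-T. Yau, Classification of isolated hypersurface singularities by their moduli algebras, {\it Invent. Math.} {\bf 69} (1982), 243--251.
\bibitem{MM} Y. Matsushima and S. Murakami, On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds, {\it Ann. of Math.} {\bf 78} (1963), 365--416.
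\bibitem{NS} Yu. P. Nesterenko and A. A. Suslin, Homology of the general linear group over a local ring, and Milnor's $K$-theory, {\it Math. USSR-Izv.} {\bf 34} (1990), 121--145.
\bibitem{Pe} V. Pestun, Topological strings in generalized complex space, arXiv:hep-th/0603145.
\bibitem{Ra} M. S. Raghunathan, On the first cohomology of discrete subgroups of semisimple Lie groups, {\it Amer. J. Math.} {\bf 87} (1965), 103--139.
\bibitem{Ro} S. Rollenske, The Kuranishi space of complex parallelisable nilmanifolds, arXiv:0803.2048.
\bibitem{Th} W. P. Thurston, {\it The geometry and topology of three-manifolds}, Princeton lecture notes (1978--80).
\bibitem{V} R. Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, {\it Invent. Math.} {\bf 164} (2006), 569--590.
\end{thebibliography}

\end{document}
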